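\documentclass{amsart}
\usepackage[top=1in, bottom=1in, left=1in, right=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem*{thm}{Main Theorem}
\newtheorem*{lem}{Main Lemma}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\PP}{\mathbb{P}^1}
\newcommand{\nm}{\mathrm{nm}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cN}{\mathcal{N}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title{Bounded Hyperbolic Components of Newton Maps in Every Degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

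\begin{abstract}
We determine the bounded hyperbolic components in the moduli space of Newton maps of any degree $d\ge 3$: they are those whose maps have degree two on the immediate basin of each root. This was known for $d\le 4$. We also show that (i) if every critical orbit of such a map visits at most $L$ Fatou components, then the ratio of the largest to the smallest distance between roots is at most $C_d(d-1)^L$, and (ii) this estimate is sharp up to the constant, in every degree.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper decides which hyperbolic components of Newton maps are bounded.

A rational map all of whose critical orbits tend to attracting cycles is called \emph{hyperbolic}; throughout, ``attracting'' includes ``superattracting''. In a moduli space of rational maps, the hyperbolic classes form an open set, whose connected components are the \emph{hyperbolic components}. A component is \emph{bounded} if it has compact closure. The dynamics on the Julia set is topologically constant on a component, and one would like to read boundedness off from this dynamics.

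\vskip 0.1in
\noindent{\bf Boundedness results.} Epstein \cite{Epstein} proved that a component of quadratic rational maps is bounded when its maps have two attracting cycles, neither of them a fixed point. Nie and Pilgrim \cite{NP2} extended this to bicritical maps. In arbitrary degree, Dudko and Luo \cite{DL} proved boundedness when the Julia set is a Sierpi\'nski carpet and the component is of disjoint type. In all three results, each critical point has an attracting cycle of its own.

\vskip 0.1in
\noindent{\bf Unboundedness results.} Paths to infinity inside a component are usually produced by pinching deformations; see Makienko \cite{Makienko} for sufficient conditions.

\vskip 0.1in
\noindent{\bf Newton maps.} Let $P$ be a polynomial of degree $d\ge 3$ with simple roots, and let
$$f(z)=N_P(z)=z-\frac{P(z)}{P'(z)}.$$
We write $Z(f)$ for the set of roots of $P$, and call them the roots of $f$. They are superattracting fixed points. The affine conjugacy classes of these maps form the moduli space $\nm_d$, of dimension $d-2$. A subset of $\nm_d$ has compact closure exactly when the \emph{spread}
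$$\sigma(f)=\frac{\max\{|r-r'|: r,r'\in Z(f)\}}{\min\{|r-r'|: r,r'\in Z(f),\ r\ne r'\}}$$
is bounded on it. Let $\Omega_r$ be the immediate basin of the root $r$. We call $r$ \emph{light} if $f:\Omega_r\to\Omega_r$ has degree two, or equivalently if $\Omega_r$ contains no zero of $P''$.

Nie and Pilgrim \cite[Theorem 1.4]{NP} showed, in every degree, that a hyperbolic component is unbounded if its maps have a root that is not light. The converse for $d=3$ is contained in the work of Roesch, Wang and Yin \cite{RWY}. For $d=4$, the main theorem of \cite{NP} gives boundedness of the components with two attracting cycles of period at least two. Gao and Nie \cite{GN} then proved the full converse for $d=4$. Their proof goes through the possible configurations of the two free critical orbits, and they leave the degrees $d\ge 5$ open.

\subsection{Main result}
We prove the converse in all degrees, with an estimate. For a hyperbolic map $f$, let $L(f)$ be the least integer such that the forward orbit of each critical point meets at most $L(f)$ Fatou components. It is the largest value of preperiod plus period over the critical Fatou components. Both $L$ and the number of light roots are constant on hyperbolic components (Lemma \ref{constant}).

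\begin{thm}
Let $d\ge 3$. A hyperbolic component $\cH\subset\nm_d$ is bounded if and only if all roots of its maps are light. Moreover, there is a constant $C_d$, depending only on $d$, such that every hyperbolic Newton map $f$ of degree $d$ whose roots are all light satisfies
$$\sigma(f)\le C_d\,(d-1)^{L(f)}.$$
\end{thm}

The ``only if'' part is the theorem of Nie and Pilgrim just quoted. The ``if'' part for $d\ge5$ and the estimate are new. The constant $C_d$ comes from a compactness argument, and we do not compute it. The theorem is deduced from a statement about a single group of roots, which makes no assumption on the remaining ones.

\begin{lem}
For each $d\ge 3$ there is a constant $C$ with the following property. Let $f$ be a hyperbolic Newton map of degree $d$, and let $S$ be a set of $m$ light roots of $f$, where $2\le m\le d-1$. Then
$$\dist(S,Z(f)\setminus S)\le C\Big(\frac{m}{m-1}\Big)^{L(f)}\diam S.$$
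\end{lem}

\begin{proof}[Proof of the Main Theorem]
Suppose that $f$ is hyperbolic and all its roots are light, and put $L=L(f)$. Let $S_2$ be a closest pair of roots. For $2\le m\le d-1$, form $S_{m+1}$ by adding to $S_m$ a nearest root outside it. The Main Lemma gives
$$\diam S_{m+1}\le \diam S_m+\dist(S_m,Z(f)\setminus S_m)\le (1+C)\Big(\frac m{m-1}\Big)^L\diam S_m.$$
Since $\prod_{m=2}^{d-1}\frac m{m-1}=d-1$, we obtain $\sigma(f)\le(1+C)^{d-2}(d-1)^L$. As $L$ is constant on the component of $f$, that component is bounded. Every other component is unbounded by \cite[Theorem 1.4]{NP}.
\end{proof}

\subsection{Idea of proof of the Main Lemma}
If $S$ is far from the other roots, it is separated from them by a long round annulus, the \emph{neck}, on which $f$ is close to a linear contraction with factor $\lambda=1-1/m$. As in \cite{Epstein} and \cite{NP}, we play the critical orbit that such a contraction must attract against a bound on the size of Fatou components.

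The main work is that bound, Proposition \ref{thin}. Call a path \emph{thin} if it lies in an attracting basin other than those of $S$, or in a certain terminal segment of an internal ray of a root in $S$. We show that a thin path cannot cross a long part of the neck. To do so we pass to a limit $g$ at the scale of $S$. The puzzles of \cite{DLSS,DS,WYZ} surround $\infty$ by barriers made of root basins of $g$ and iterated preimages of $\infty$. Using the graphs of such a limit to confine Fatou components of nearby maps is an idea of Gao and Nie \cite{GN}. They perturb the graphs, which requires the orbits of the vertices in the Julia set to avoid critical points. We do not perturb the barrier. Instead we observe that a long thin path must slip through a barrier near a preimage of $\infty$, so that one of its forward images contains another long thin path. This cannot go on forever, because compact connected subsets of attracting basins shrink under iteration. Collisions of roots inside $S$ are handled by induction on $m$.

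It follows that a critical orbit which spends much more than $L$ steps in the neck is already in an immediate basin of $S$ when it enters. These basins contain no critical points except the roots, so the orbit does not obstruct the continuation of inverse branches of $f$ along the neck. A finite version of Fatou's argument, that an attracting fixed point attracts a critical point, then bounds the length of the neck.

\subsection{Collisions of roots and sharpness}
The Main Lemma applies to unbounded components too, and immediately restricts the way their maps can degenerate.

\begin{corollary}
Let $\cH\subset\nm_d$ be any hyperbolic component, let $[f_n]\in\cH$, and let $S_n\subsetneq Z(f_n)$ have at least two elements. If $\diam S_n/\dist(S_n,Z(f_n)\setminus S_n)\to0$, then for all large $n$ the set $S_n$ contains a root that is not light.
\end{corollary}

The estimate in the Main Theorem can be improved only in the constant.

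\begin{theorem}\label{sharp}
For each $d\ge3$ there is $c>0$ such that, for every sufficiently large integer $L$, some postcritically finite hyperbolic Newton map $f$ of degree $d$ has only light roots and satisfies $L(f)\le L$ and $\sigma(f)\ge c\,(d-1)^L$.
\end{theorem}

\subsection{Outline}
Section \ref{pre} states the results we quote and introduces necks and thin paths. Section \ref{limits} describes how limits of thin paths can meet the root basins of a limit map, and section \ref{constraints} uses this to bound thin paths. The Main Lemma is proved in section \ref{bounded}, and Theorem \ref{sharp} in section \ref{examples}.

\section{Complex analytic preliminaries}\label{pre}

The degree $d\ge3$ is fixed from now on. We write $A(s,t)=\{s\le|z|\le t\}$. A connected set \emph{crosses} $A(s,t)$ if it meets both boundary circles. Paths are compact. A path crossing an annulus has a subpath that crosses the annulus and is contained in it.

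Hyperbolic metrics have curvature $-1$. By the Koebe one-quarter theorem, the hyperbolic distance of a simply connected domain $V\subset\C\setminus\{a\}$ satisfies
\begin{equation}\label{koebe}
\big|\log|x-a|-\log|y-a|\big|\le 2\,d_V(x,y)\qquad (x,y\in V).
\end{equation}
For standard facts on iteration we refer to \cite{Milnor}.

\subsection{Newton maps}
Limits of Newton maps involve multiple roots. Let $g=N_P$, where $P$ is any polynomial with at least two distinct roots. The fixed points of $g$ are $\infty$, which is repelling, and the roots of $P$. A root of multiplicity $\mu$ has multiplier $1-1/\mu$. Let $\cB(g)$ be the union of the full basins of the roots. A \emph{prepole} is a point $z\in\C$ with $g^k(z)=\infty$ for some $k\ge1$. We use three known results.

\begin{theorem}\label{known}
Let $g=N_P$, where $P$ has at least two distinct roots.
\begin{enumerate}
\item Every Fatou component of $g$ is simply connected.
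\item If $g$ has degree two on the immediate basin of a root, then that basin is a Jordan domain in $\PP$.
\item The point $\infty$ has arbitrarily small neighborhoods whose boundaries consist of prepoles and points of $\cB(g)$.
\end{enumerate}
\end{theorem}

Part (1) is due to Shishikura \cite{Shishikura}. When $P$ has at least three distinct roots, part (2) is \cite[Theorem 1.1]{WYZ}, and part (3) is the triviality of the fiber of $\infty$ in the Newton puzzle; see \cite[\S3]{DLSS} and \cite[Lemma 4.5]{DS}, and also \cite{WYZ}. The neighborhoods are the unions of the puzzle pieces of a given depth that contain $\infty$. Their boundaries consist of internal rays and equipotentials in $\cB(g)$, together with prepoles. The puzzle is built for maps whose critical orbits in $\cB(g)$ are finite. The general case follows because $g$ is conjugate to such a map, on a neighborhood of $\PP\setminus\cB(g)$, by a homeomorphism of the sphere fixing $\infty$ \cite[Proposition 2.8]{DLSS}.

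When $P$ has exactly two distinct roots, $g$ is a quadratic map with two attracting fixed points. Then $\PP\setminus\cB(g)$ is a Jordan curve in which the prepoles are dense, and (2) and (3) are immediate.

The letter $f$ will always denote the Newton map of a degree $d$ polynomial with simple roots.

\begin{lemma}\label{constant}
The number $L(f)$ and the number of light roots of $f$ are constant on each hyperbolic component.
\end{lemma}
\begin{proof}
It suffices to consider a holomorphic family $\{f_u\}_{u\in\D}$ of hyperbolic Newton maps. The Julia sets move holomorphically \cite[\S4.1]{McMullen}, and the motion extends to a motion $H_u$ of the sphere \cite{Slodkowski}. The maps $H_u^{-1}\circ f_u\circ H_u$ preserve the Fatou set of $f_0$ and have their branch points in it. These maps and their branch points vary continuously with $u$. Hence neither the induced map on Fatou components nor the number of critical points in a component depends on $u$.
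\end{proof}

\subsection{Clusters and necks}
A \emph{cluster of size $m$} is a pair $(f,S)$ with $S\subset Z(f)$ and $2\le m=\#S\le d-1$. It is \emph{light} if every root in $S$ is light. It is \emph{normalized} if $0\in S$ and $\diam S=1$, which can be arranged by an affine conjugacy. For a normalized cluster we put
$$\lambda=1-\frac1m,\qquad \rho=\min\{|r|:r\in Z(f)\setminus S\},\qquad \Omega_S=\bigcup_{r\in S}\Omega_r.$$
Note that $1/2\le\lambda<1$ and $S\subset\overline\D$.

\begin{lemma}\label{linear}
Let $(f,S)$ be a normalized cluster, $z\ne0$ and $k\ge0$. If
$$\varepsilon:=\frac1{\lambda^k|z|}+\frac{|z|}\rho\le\frac1{16d^2},\qquad\text{then}\qquad \Big|\frac{f^k(z)}{\lambda^kz}-1\Big|\le8d^2\varepsilon.$$
\end{lemma}
\begin{proof}
Write $\sum_{r\in Z(f)}z/(z-r)=m+E(z)$. For $2\le|z|\le\rho/2$ we have $|E(z)|\le2d(1/|z|+|z|/\rho)$. Also
$$\frac{f(z)}{\lambda z}-1=\frac{E(z)}{(m-1)(m+E(z))},$$
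and this has modulus at most $|E(z)|$ when $|E(z)|\le1$. By induction on $k$, we may assume that $|f^j(z)|$ is within a factor $2$ of $\lambda^j|z|$ for $j<k$. Since $1/(1-\lambda)=m\le d$,
$$\sum_{j<k}|E(f^j(z))|\le4d\sum_{j<k}\Big(\frac1{\lambda^j|z|}+\frac{\lambda^j|z|}\rho\Big)\le4d^2\varepsilon\le\frac14.$$
Multiplying the $k$ one-step estimates gives an error of at most $e^{4d^2\varepsilon}-1\le8d^2\varepsilon$.
\end{proof}

Fix $R=1000d^3$. The \emph{neck} of a normalized cluster is the possibly empty annulus $\cN=A(R,\rho/R)$. By Lemma \ref{linear},
\begin{equation}\label{tenth}
|f^k(z)-\lambda^kz|\le\tfrac1{10}\lambda^k|z|\qquad\text{whenever } z,\ \lambda^kz\in A(R/2,2\rho/R).
\end{equation}
If $y$ and $\lambda^{-k}y$ lie in $\cN$, Rouch\'e's theorem therefore gives a unique solution $z=h_k(y)$ of
\begin{equation}\label{branch}
f^k(z)=y,\qquad |z-\lambda^{-k}y|<\tfrac12\lambda^{-k}|y|,
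\end{equation}
and this solution is simple. Thus $h_k$ is a holomorphic branch of $f^{-k}$ on $A(R,\lambda^k\rho/R)$.

\subsection{Cores, tails and thin paths}
Let $(f,S)$ be a light cluster and $r\in S$. There is a conformal map $\phi_r:\D\to\Omega_r$ with $f(\phi_r(w))=\phi_r(w^2)$. Since $\Omega_r\subset\C$ omits the other roots in $S$, Koebe's theorems give
\begin{equation}\label{growth}
|\phi_r'(0)|\le4\diam S,\qquad |\phi_r(w)-r|\le\frac{4|w|}{(1-|w|)^2}\diam S.
\end{equation}
For $0<|\theta|\le\pi$, the \emph{tail} of $r$ of angle $\theta$ is
$$\tau_r(\theta)=\{\phi_r(e^{-s+i\theta}):0<s\le|\theta|\},$$
and its \emph{base} is the point with $s=|\theta|$. If $|\theta|\le\pi/2$, then $f(\tau_r(\theta))=\tau_r(2\theta)$. The \emph{core} of $\Omega_r$ consists of $r$ and the points $\phi_r(e^{-s+i\theta})$ with $s>0$ and $|\theta|\le\min(s,\pi)$. So $\Omega_r$ is the union of the core and the tails, and each tail meets the core at its base.

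If $|\arg\zeta|\le\pi/4$, the segment $[\zeta,2\zeta]$ has hyperbolic length at most $\sqrt2\log2<1$ in the right half-plane. Applying $\zeta\mapsto\phi_r(e^{-\zeta})$, we get
\begin{equation}\label{core}
d_{\Omega_r}(x,f(x))<1\qquad\text{for every } x \text{ in the core.}
\end{equation}
The \emph{fixed ray} $\phi_r([0,1))$ lies in the core. By \eqref{core}, its accumulation points on $\partial\Omega_r$ are fixed by $f$, so it tends to $\infty$.

\begin{definition}
A path is \emph{thin} for the light cluster $(f,S)$ if it lies either in one tail of a root in $S$, or in the basin of an attracting cycle that is not a root in $S$.

A number $M>1$ is \emph{admissible for size $m$} if, for every normalized light cluster of size $m$, no thin path crosses an annulus $A(t,Mt)$ contained in the neck.
\end{definition}

Subpaths of thin paths are thin, and any number larger than an admissible one is admissible.

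\section{Limits of light clusters}\label{limits}

This section prepares the inductive step in the proof that admissible numbers exist. We fix $m$, and assume that $M_0>1$ is admissible for all sizes less than $m$. For $m=2$ this is no condition.

Let $(f_n,S_n)$ be normalized light clusters of size $m$ with $\rho_n\to\infty$. After passing to a subsequence, $S_n$ converges, with multiplicities, to the set of roots of a polynomial $P$ of degree $m$. Since $\diam S_n=1$, the polynomial $P$ has at least two distinct roots. Put $g=N_P$. Then $f_n\to g$ locally uniformly, in the spherical metric, on the complement in $\C$ of the multiple roots of $P$. We will repeatedly use the following consequence: $f_n^k\to g^k$ uniformly near $z$, provided that none of $z,g(z),\dots,g^{k-1}(z)$ is $\infty$ or a multiple root.

A \emph{thin limit} is a continuum $X\subset\C$, not a single point, that is the Hausdorff limit along some subsequence of paths $\alpha_n$ thin for $(f_n,S_n)$. Our goal is the following.

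\begin{proposition}\label{short}
After passing to a subsequence of $(f_n,S_n)$, the following holds. For every $R'>0$ there is $R''>R'$ such that no thin limit contains points $x,y\in\cB(g)$ with $|x|\le R'$ and $|y|\ge R''$.
\end{proposition}

\subsection{Limits of cores}
The first lemma is a standard use of Carath\'eodory limits; compare \cite{PR} and \cite[\S7]{NP}.

\begin{lemma}\label{corelimit}
Let $r_n\in S_n$, let $x_n$ lie in the core of $\Omega_{r_n}$, and suppose $x_n\to x\in\C$. Then $x\in\cB(g)$. If $x$ is not a root of $P$, then along a subsequence there is a domain $W\subset\cB(g)$, containing $x$ and $g(x)$, each compact subset of which lies in $\Omega_{r_n}$ for large $n$.
\end{lemma}
\begin{proof}
We may assume that $x$ is not a root, so $f_n(x_n)\to g(x)\ne x$. Let $\chi_n:\D\to\Omega_{r_n}$ be conformal with $\chi_n(0)=x_n$. Its image omits a point of $S_n\subset\overline\D$, so $\chi_n'(0)$ is bounded and a subsequence converges to a holomorphic map $\chi:\D\to\C$. By \eqref{core}, $f_n(x_n)=\chi_n(u_n)$ with $|u_n|\le1/2$. Hence $W=\chi(\D)$ contains both $x$ and $g(x)$. So $\chi$ is univalent, and each compact subset of $W$ lies in $\Omega_{r_n}$ for large $n$.

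A finite repelling periodic point of $g$ is a limit of repelling periodic points of $f_n$, so it cannot lie in $W$. Thus $W$ lies in a Fatou component of $g$, which is fixed because it contains $x$ and $g(x)$. The map $g$ has no indifferent fixed point, and no Herman ring by Theorem \ref{known}(1). So this component is the immediate basin of a root.
\end{proof}

\subsection{Basins of simple roots}
Let $a$ be a simple root of $P$, and let $a_n\in S_n$ tend to $a$. The derivatives $\phi_{a_n}'(0)=2/f_n''(a_n)$ stay away from $0$, and they are bounded by \eqref{growth}. Passing to a subsequence, $\phi_{a_n}$ converges to a univalent map $\phi$ with $\phi(0)=a$ and $g(\phi(w))=\phi(w^2)$.

The image $\phi(\D)$ is the whole immediate basin of $a$. Otherwise there would be $w_j$ with $|w_j|\to1$ and $\phi(w_j)\to z$ for some $z$ in that basin. Then $\phi(w_j^{2^k})\to g^k(z)\in\phi(\D)$ for a large fixed $k$, contradicting univalence. So $g$ has degree two on this basin. By Theorem \ref{known}(2), $\phi$ extends to an embedding $\overline\D\to\PP$. The point $\phi(1)$ is a fixed point in the Julia set, so $\phi(1)=\infty$. We make this choice of subsequence for every simple root.

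\begin{lemma}\label{simple}
For every $R'>0$ there is $R''$ such that no thin limit contains points $x,y$, both in basins of simple roots of $P$, with $|x|\le R'$ and $|y|\ge R''$.
\end{lemma}
\begin{proof}
Let $X=\lim\alpha_n$ be a thin limit, and let $x,y\in X$ lie in basins of simple roots. Let $a$ be the root attracting $x$, with $a_n$ and $\phi$ as above. Choose $x_n\in\alpha_n$ tending to $x$, and $k$ with $g^k(x)\in\phi(\{|w|<1/2\})$. For large $n$ we have $f_n^k(x_n)\in\phi_{a_n}(\{|w|<1/2\})$. So the thin path $\alpha_n$ lies in the basin of $a_n$, and hence in a tail $\tau_{a_n}(\theta_n)$. Moreover $x_n=\phi_{a_n}(w_n)$ with $|w_n|^{2^k}<1/2$, so $w_n$ stays in a compact subset of $\D$.

The same reasoning applies to $y$, necessarily with the same root. Taking limits along a subsequence, we find
$$x=\phi(e^{-s+i\theta}),\qquad y=\phi(e^{-s'+i\theta}),\qquad 0<s,s'\le|\theta|\le\pi.$$
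Now $\phi$ is an embedding of $\overline\D$ with $\phi(1)=\infty$. If $|y|$ is large enough, depending only on $R'$ and $\phi$, then $\theta$ is small, hence $s$ is small, and hence $|x|>R'$.
\end{proof}

\subsection{Basins of multiple roots}
Here we use the number $M_0$.

\begin{lemma}\label{multiple}
Let $a$ be a multiple root of $P$. After passing to a subsequence of $(f_n,S_n)$, there is a constant $C_a$ such that every thin limit $X$ meeting the basin of $a$ satisfies $|y-a|\le C_a|x-a|$ for all $x,y\in X$.
\end{lemma}
\begin{proof}
Let $\mu<m$ be the multiplicity of $a$, and put $\kappa=1-1/\mu$. Let $\Phi$ be the Koenigs function on the full basin of $a$, so that $\Phi\circ g=\kappa\Phi$, $\Phi(a)=0$ and $\Phi'(a)=1$. Each component of a set $\{|\Phi|<b\}$ is mapped by some iterate of $g$ into a small disk about $a$, and so is relatively compact in the basin.

Let $S_n^a\subset S_n$ consist of the $\mu$ roots tending to $a$. Choose $a_n\in S_n^a$, and put $\delta_n=\diam S_n^a\to0$. Then $(f_n,S_n^a)$ is a light cluster of size $\mu$, normalized in the coordinate $(z-a_n)/\delta_n$. For some $\eta>0$ and all large $n$, its neck contains $\{R\delta_n\le|z-a_n|\le\eta\}$.

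\smallskip
\noindent{\bf Step 1: Choice of the subsequence.} Choose distinct roots $r_n^1,r_n^2\in S_n^a$. Their fixed rays meet a fixed small circle about $a$. Lemma \ref{corelimit}, applied to the intersection points, gives a subsequence and domains $W^1,W^2$ in the basin of $a$. Each $W^i$ contains some point other than $a$ together with its image under $g$, both close to $a$. Each compact subset of $W^i$ lies in $\Omega_{r_n^i}$ for large $n$. Put
$$O^i=\bigcup_{j\in\mathbb Z}\kappa^j\,\Phi(W^i)\setminus\{0\}.$$
The domain $\Phi(W^i)\setminus\{0\}$ contains a path from some point $\zeta$ to $\kappa\zeta$. The images of this path under multiplication by all powers $\kappa^j$ form a connected set $\ell^i\subset O^i$, which is closed in $\C^*$ and accumulates at $0$ and $\infty$. Define
$$E^i=A(1,8M_0^2)\setminus O^i,\qquad Q^i=\{1/2<|\zeta|<9M_0^2\}\setminus\ell^i.$$
The open set $Q^i$ has connected complement in $\PP$, so its components are simply connected. The set $E^i$ is a compact subset of $Q^i$. It meets finitely many components, each in a set of finite hyperbolic diameter. Let $D$ bound these diameters for $i=1,2$.

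Now let $X=\lim\alpha_n$ be a thin limit meeting the basin of $a$. The intersection is uncountable, so it contains a point $x_0$ with $\Phi(x_0)\ne0$.

\smallskip
\noindent{\bf Step 2: For each fixed $k$, the path $f_n^k(\alpha_n)$ is thin for $(f_n,S_n^a)$ when $n$ is large.} This is clear when $\alpha_n$ is not in the basin of a root in $S_n^a$. For the remaining $n$, the path $\alpha_n$ lies in a tail of such a root, of angle $\theta_n$. Suppose that $|\theta_n|$ stays away from $0$ along a subsequence. By \eqref{growth}, the base of the tail is then within $O(\delta_n)$ of $a_n$. The tail also contains points tending to $x_0\ne a$. So a subpath of it crosses an annulus of ratio $M_0$ in the neck of $S_n^a$, which is impossible. Therefore $\theta_n\to0$, and for large $n$ the path $f_n^k(\alpha_n)$ lies in the tail of angle $2^k\theta_n$.

\smallskip
\noindent{\bf Step 3: $X$ lies in the basin of $a$, and $\Phi(X)\subset\kappa^jE^i$ for some $i$ and $j$.} Let $U$ be the component containing $x_0$ of
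$$\{z:(2M_0)^{-1}<|\Phi(z)/\Phi(x_0)|<2M_0\}.$$
If $X\not\subset U$, then $X$ contains a point $x_1\in\partial U$. This point lies in the basin, and $|\Phi(x_1)/\Phi(x_0)|=(2M_0)^{\pm1}$. For large $k$, the points $g^k(x_0)$ and $g^k(x_1)$ lie in $\{0<|z-a|<\eta\}$, and their distances to $a$ differ by a factor greater than $M_0$. For large $n$, the path $f_n^k(\alpha_n)$ then crosses an annulus of ratio $M_0$ in the neck of $S_n^a$, contrary to Step 2. So $X\subset U$. As $\kappa\ge1/2$, it follows that $\Phi(X)\subset\kappa^jA(1,8M_0^2)$ for some $j\in\mathbb Z$.

For at least one $i\in\{1,2\}$, infinitely many $\alpha_n$ are disjoint from the basin of $r_n^i$. Suppose that $z\in X$ and $\Phi(z)\in O^i$. Then $g^k(z)=g^l(w)$ for some $k,l\ge0$ and some $w\in W^i$ with $\Phi(w)\ne0$. The orbits of $z$ and $w$ avoid $\infty$ and the roots. If $\Delta\subset W^i$ is a small closed disk about $w$, then for large $n$ the set $f_n^l(\Delta)\subset\Omega_{r_n^i}$ contains a fixed neighborhood of $g^k(z)$. So it meets $f_n^k(\alpha_n)$, contrary to the choice of $i$. Thus $\Phi(X)$ avoids $O^i=\kappa^jO^i$, and $\Phi(X)\subset\kappa^jE^i$.

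\smallskip
\noindent{\bf Step 4: Pulling back with bounded degree.} Let $Q$ be the component of $\kappa^jQ^i$ containing $\Phi(X)$. For $k\ge0$, let $V_k$ be the component of $\Phi^{-1}(\kappa^kQ)$ containing $g^k(X)$. Each map $g:V_k\to V_{k+1}$ is proper, and $\Phi:V_k\to\kappa^kQ$ is conformal for large $k$.

Each $V_k$ is simply connected. Indeed, a Jordan curve in $V_k$ bounds a disk in the basin by Theorem \ref{known}(1), and by the argument principle $\Phi$ maps this disk into the simply connected domain $\kappa^kQ$. So $g$ is univalent on $V_k$ unless $V_k$ contains a critical point $c$, in which case
$$\kappa^{j+k}/2<|\Phi(c)|<9M_0^2\kappa^{j+k}.$$
For each $c$, the number of such $k$ is bounded in terms of $M_0$ and $\kappa$. Hence the proper map $\Phi:V_0\to Q$ has degree at most some $N$ independent of $X$.

We finish with a familiar distortion estimate; compare \cite{ST}. Uniformize $V_0$ and $Q$ by $\D$, sending a point of $\Phi(X)$ to $0$. Then $\Phi$ becomes a Blaschke product of degree at most $N$, of modulus at most $\tanh(D/2)$ on $X$. At each point of $X$, one of its factors has modulus at most $\tanh(D/2)^{1/N}$. So the connected set $X$ is covered by at most $N$ hyperbolic disks of bounded radius, and its diameter in $V_0$ is bounded in terms of $N$ and $D$. Since $a\notin V_0$, the lemma follows from \eqref{koebe}.
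\end{proof}

\begin{proof}[Proof of Proposition \ref{short}]
Pass to a subsequence that works for all roots of $P$. If a thin limit meets the basin of a multiple root, apply Lemma \ref{multiple}. Otherwise apply Lemma \ref{simple}.
\end{proof}

\section{Constraints on thin paths via puzzles}\label{constraints}

The next result does not assume hyperbolicity, and involves no bound on periods.

\begin{proposition}\label{thin}
There is $M=M(d)>1$ such that, for every normalized light cluster, no thin path crosses an annulus $A(t,Mt)$ contained in the neck.
\end{proposition}
\begin{proof}
We argue by induction on the size $m$. Suppose that some number is admissible for all smaller sizes, but none is admissible for size $m$. Then for each $n\ge2$ there is a normalized light cluster $(f_n,S_n)$ of size $m$ with a thin path $\alpha$ crossing an annulus $A(t_n,nt_n)$ in its neck. In particular $\rho_n\to\infty$. We pass to a subsequence with a limit $g$ as in section \ref{limits}, for which Proposition \ref{short} holds.

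\smallskip
\noindent{\bf Step 1: For large $n$, some thin path crosses $A(3R,nR/2)$.} We may assume $\alpha\subset A(t_n,nt_n)$. Let $k\ge0$ be largest with $\lambda^kt_n\ge R$. By \eqref{tenth}, each $f_n^j(\alpha)$ with $j\le k$ contains a point of modulus at least $nR/2$, and $f_n^k(\alpha)$ contains a point of modulus at most $3R$. If $f_n^k(\alpha)$ is thin, we are done. If not, some $f_n^j(\alpha)$ with $j<k$ lies in a tail of angle $|\theta|>\pi/2$. By \eqref{growth}, the base of this tail has modulus at most $3$, so the tail contains the required path.

\smallskip
\noindent{\bf Step 2: Two barriers.} Put $R_1=3R$. By Theorem \ref{known}(3), there is $R_2>R_1$ such that every continuum crossing $A(R_1,R_2)$ contains a prepole of $g$ or a point of $\cB(g)$. Let $R_3>R_2$ be given by Proposition \ref{short} for $R'=R_2$. Then choose $R_4>R_3$ so that $A(R_3,R_4)$ has the same property as $A(R_1,R_2)$. Put $A=A(R_1,R_4)$.

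\smallskip
\noindent{\bf Step 3: Thin crossings reproduce.} We claim that for all large $n$, if a thin path $\alpha$ crosses $A$, then some image $f_n^k(\alpha)$ with $k\ge1$ contains a thin path crossing $A$.

Suppose that $\alpha_n$ are counterexamples along a subsequence. Taking subpaths, we may assume $\alpha_n\subset A$. Choose subpaths $\alpha_n^1\subset A(R_1,R_2)$ and $\alpha_n^2\subset A(R_3,R_4)$ crossing these annuli. Pass to a subsequence along which all three sequences have Hausdorff limits. By the choice of $R_3$, the limits of $\alpha_n^1$ and $\alpha_n^2$ cannot both meet $\cB(g)$. So there are subpaths $\alpha_n'\subset\alpha_n$ converging to a continuum $X\subset\C\setminus\cB(g)$ that crosses one of the two annuli. By Step 2, there are $z_0\in X$ and $k\ge1$ with $g^k(z_0)=\infty$.

Choose $y\in X$ with $g^k(y)\ne\infty$. Letting $n\to\infty$ in Lemma \ref{linear} gives $|g(z)|\le\lambda|z|+8d^2\le|z|-1$ for $R\le|z|<\infty$. So after increasing $k$, we may assume $|g^k(y)|<R_1$. The compact set
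$$G=\{z\in\C:|g^k(z)|\le R_4+1\}$$
contains $y$ in its interior and does not contain $z_0$. For large $n$, the path $\alpha_n'$ therefore has a subpath $\alpha_n''\subset G$ joining a point $y_n\to y$ to $\partial G$.

The paths $\alpha_n''$ accumulate only on $X\cap G$. The first $k$ iterates of a point of $X\cap G$ are finite and are not roots, so $f_n^k\to g^k$ uniformly near this compact set. Hence, for large $n$, the path $\beta_n=f_n^k(\alpha_n'')$ crosses $A$. The paths $\beta_n$ accumulate only on $g^k(X\cap G)$, which is a compact subset of $\C\setminus\cB(g)$.

If $\alpha_n$ lies in the basin of a cycle that is not a root in $S_n$, then so does $\beta_n$. Otherwise $\beta_n$ lies in an internal ray in the immediate basin of a root in $S_n$. By Lemma \ref{corelimit} it contains no core point when $n$ is large, so it lies in a tail. In both cases $\beta_n$ is thin. This contradicts the choice of $\alpha_n$ and proves the claim.

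\smallskip
\noindent{\bf Step 4: Conclusion.} Fix a large $n$. By Step 1, some thin path $\alpha$ crosses $A$. Applying Step 3 repeatedly, we see that $f_n^k(\alpha)$ crosses $A$ for arbitrarily large $k$. But $\alpha$ is a compact connected subset of an attracting basin, so the diameter of $f_n^k(\alpha)$ tends to $0$ as $k\to\infty$. This contradiction completes the induction.
\end{proof}

From now on $M$ is as in Proposition \ref{thin}, and $K=100MR$.

\begin{corollary}\label{channel}
Let $(f,S)$ be a normalized light cluster.
\begin{enumerate}
\item Each $z\in\Omega_S\cap A(MR,\rho/(MR))$ is joined to $f(z)$ by a path in $\Omega_S\cap A(|z|/(10M),10M|z|)$.
\item If $z$ and $\lambda^kz$ lie in $A(2K,\rho/(2K))$ and $f^k(z)\in\Omega_S$, then $z\in\Omega_S$.
\end{enumerate}
\end{corollary}
\begin{proof}
(1) Let $z\in\Omega_r$. If $z$ is in the core, put $b=z$ and let $\alpha$ be the constant path. Otherwise let $\alpha$ join $z$ along its tail to the base $b$. By Proposition \ref{thin}, $\alpha\subset A(|z|/M,M|z|)\subset\cN$. Let $\beta$ be the hyperbolic geodesic in $\Omega_r$ from $b$ to $f(b)$. By \eqref{core}, and \eqref{koebe} with $a\in S\setminus\{r\}$, we have $\beta\subset A(|b|/10,10|b|)$. By \eqref{tenth}, the path formed by $\alpha$, $\beta$ and $f(\alpha)$ has the required property.

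(2) By \eqref{tenth}, the points $z,\dots,f^k(z)$ lie in $A(K,\rho/K)$. So it suffices to show that $x\in A(K,\rho/K)$ and $f(x)\in\Omega_S$ imply $x\in\Omega_S$. By (1), $f(x)$ is joined to $f^2(x)$ by a path in $\Omega_S\cap A(R,\lambda\rho/R)$. The branch $h_1$ maps it to a path in the Fatou set from $x$ to $f(x)$. Hence $x$ and $f(x)$ lie in the same Fatou component.
\end{proof}

\section{Boundedness}\label{bounded}

We now bring in the critical orbits.

\begin{proof}[Proof of the Main Lemma]
Normalize the cluster $(f,S)$, and write $L=L(f)$. Put
$$t=8MK\lambda^{-L},\qquad T=\frac{\rho}{4K^2}.$$
Since $\dist(S,Z(f)\setminus S)\le\rho$, it suffices to bound $T/t$ in terms of $d$. We may assume $t<T$. Let $D_0\subset D_1\subset D_2$ be the open disks about $0$ of radii $t$, $T$ and $2KT=\rho/(2K)$.

\smallskip
\noindent{\bf Step 1: Every point $v\in D_2\setminus D_0$ on a critical orbit lies in $\Omega_S$.} The orbit of $v$ meets at most $L$ Fatou components. So there are integers $0\le q<q+p\le L$ such that $f^q(v)$ and $f^{q+p}(v)$ lie in the same component $U$, and $f^p(U)=U$. Let $s$ be the least integer with $\lambda^{-s}\ge2M$; then $\lambda^{-s}\le4M$. Let $p'$ be the least multiple of $p$ with $p'\ge s$. Then $q+p'\le L+s$, so $\lambda^{q+p'}|v|\ge2K$.

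By \eqref{tenth}, the points $f^q(v)$ and $f^{q+p'}(v)$ of $U$ lie in the neck, and the ratio of their moduli is at least $\frac9{11}\cdot2M>M$. By Proposition \ref{thin}, a path joining them in $U$ is not thin. Since $f$ is hyperbolic, $U$ lies in an attracting basin, which must therefore be the basin of some $r\in S$. As $U$ is periodic, $U=\Omega_r$. Corollary \ref{channel}(2) now gives $v\in\Omega_S$.

\smallskip
\noindent{\bf Step 2: A disk adapted to $\Omega_S$.} We construct a simply connected domain $Y$, with $D_1\subset Y\subset D_2$, such that every point of $\Omega_S\cap Y$ is joined to $D_0$ by a path in $\Omega_S\cap Y$.

Let $x\in\Omega_S\cap D_1$. By \eqref{tenth}, the orbit of $x$ enters $D_0$, and until then stays in $\{|z|<2T\}$. Concatenating the paths given by Corollary \ref{channel}(1), we join $x$ to $D_0$ inside $\Omega_S\cap D_2$. Thus every component of $\Omega_S\cap D_2$ that meets $D_1$ also meets $D_0$.

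Let $Y_0$ be the union of $D_1$ and these components. Let $Y$ be the complement of the component of $\PP\setminus Y_0$ containing $\infty$. Then $Y$ is a simply connected domain and $Y_0\subset Y\subset D_2$. Any other component $E$ of $\Omega_S\cap D_2$ is disjoint from $Y_0$. Its closure meets $\partial D_2$, since otherwise $E$ would be a whole basin $\Omega_r$ and would contain $r\in D_1$. So $E\cup(\PP\setminus D_2)$ is a connected subset of $\PP\setminus Y_0$, and $E\cap Y=\emptyset$. Hence $Y$ has the stated property.

\smallskip
\noindent{\bf Step 3: Continuing an inverse branch.} Let $k\ge0$ be largest with $\lambda^{-k}t\le T$. The branch $h_k$ of \eqref{branch} is defined near $\partial D_0$, and
\begin{equation}\label{curve}
T/4<|h_k(y)|<3T/2\qquad(y\in\partial D_0).
\end{equation}
We claim that it extends to a branch of $f^{-k}$ on $Y\setminus D_0$.

By Step 1, the finitely many critical values of $f^k$ in $Y\setminus\overline{D_0}$ all lie in $\Omega_S$. Join them in turn to $D_0$ by simple polygonal arcs in $\Omega_S\cap Y$, stopping each arc when it first meets $\partial D_0$ or an earlier arc. The result is a finite union $\Gamma\subset(\Omega_S\cap Y)\setminus D_0$ of disjoint trees. It contains these critical values, and each tree meets $\partial D_0$ in exactly one point.

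Consider one tree, lying in $\Omega_r\setminus\{r\}$ and attached at $y\in\partial D_0$. Corollary \ref{channel}(2) applies to $z=h_k(y)$ and gives $h_k(y)\in\Omega_r$. Since $r$ is light, $f^k:\Omega_r\setminus\{r\}\to\Omega_r\setminus\{r\}$ is an unbranched covering. So $h_k$ continues to a neighborhood of the tree. In this way we extend $h_k$ to a neighborhood of $\partial D_0\cup\Gamma$.

The set $Y\setminus(\overline{D_0}\cup\Gamma)$ is a topological annulus without critical values of $f^k$, so $f^k$ is a covering over it. The extended branch is a section of this covering over a collar of the inner end. The collar carries the fundamental group, so the section extends over the whole annulus. This proves the claim.

\smallskip
\noindent{\bf Step 4: The modulus estimate.} Call the extension $H$. It is injective because $f^k\circ H=\mathrm{id}$. So $\mathcal R=H(D_1\setminus\overline{D_0})$ is conformally equivalent to $\{t<|z|<T\}$. It contains no fixed point of $f$, because $D_1\setminus\overline{D_0}$ contains none.

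By \eqref{branch}, the Jordan curve $\gamma=H(\partial D_0)$ winds once, positively, about $0$. Since $H$ preserves orientation, $\mathcal R$ lies outside $\gamma$, and the closed disk bounded by $\gamma$ is one complementary component of $\mathcal R$. By \eqref{curve}, this component contains $0$ and a point $z_1$ with $|z_1|>T/4$, and it lies in $\{|z|<3T/2\}$. The other component therefore contains $\infty$ and a root $z_2$ with $|z_2|=\rho=4K^2T$. Teichm\"uller's estimate for a ring separating $\{0,z_1\}$ from $\{z_2,\infty\}$ \cite[Chapter III]{Ahlfors} gives
$$\frac Tt\le16\Big(\frac{|z_2|}{|z_1|}+1\Big)\le16(16K^2+1).$$
The right side depends only on $d$.
\end{proof}

\section{Proof of Theorem \ref{sharp}}\label{examples}

We place the roots at $d-1$ different scales, and arrange that a periodic critical orbit runs down each of the $d-2$ necks between them.

\begin{proof}
For $m\ge1$, the Newton map of $z^m(z-1)$ is
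$$g_m(z)=\frac{z\,(mz-m+1)}{(m+1)z-m}.$$
It has a simple pole at $p_m=m/(m+1)$. Let $2\le m\le d-1$ and $\lambda_m=1-1/m$. The map $g_m$ has multiplier $\lambda_m$ at $0$ and a simple critical point at $c_m=(m-1)/(m+1)$. Since $0<g_m(z)<z$ on $(0,c_m]$, the orbit of $c_m$ tends to $0$ without reaching it. By Koenigs' theorem, the limit
$$b_m=\lim_{j\to\infty}\lambda_m^{-j}g_m^j(c_m)$$
exists and is not zero. Near $\infty$ we have $g_{m-1}(z)=\lambda_mz+O(1)$, so the Poincar\'e function
$$\Psi_m(\zeta)=\lim_{j\to\infty}g_{m-1}^j(\lambda_m^{-j}\zeta)$$
exists as a locally uniform limit on $\PP\setminus\{0\}$. It is nonconstant, it fixes $\infty$, and its image contains the Julia set of $g_{m-1}$. So we can choose $u_m^*\in\C^*$ with $\Psi_m(u_m^*b_m)=p_{m-1}$. Choose also a closed disk $\Delta_m\subset\C^*$ about $u_m^*b_m$ on which $\Psi_m$ omits $0$ and $\infty$.

Let $u=(u_2,\dots,u_{d-1})$ range over a closed polydisk about $u^*$, so small that each $u_mb_m$ lies in the interior of $\Delta_m$. For large $k$, let $f=f_{k,u}$ be the Newton map with roots
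$$r_1=0,\qquad r_2=1,\qquad r_{m+1}=u_m\lambda_m^{-k}r_m\quad(2\le m\le d-1).$$
All limits as $k\to\infty$ below are uniform in $u$. For $1\le m\le d-1$, the maps $F_m(z)=f(r_{m+1}z)/r_{m+1}$ converge to $g_m$ locally uniformly on $\C^*$. So for $2\le m\le d-1$, the map $f$ has a simple critical point $\omega_m$ with $\omega_m/r_{m+1}\to c_m$. Since $\omega_m/r_m\to\infty$, there is also a point $y_m$ with $f(y_m)=\omega_m$ and $y_m/r_m\to p_{m-1}$. Both points depend holomorphically on $u$. We claim that
\begin{equation}\label{transit}
f^k(\omega_m)/r_m\longrightarrow\Psi_m(u_mb_m).
\end{equation}

Fix a large $j$. Then $f^j(\omega_m)/r_{m+1}\to g_m^j(c_m)$. After normalizing the cluster $\{r_1,\dots,r_m\}$, apply Lemma \ref{linear} to the point $f^j(\omega_m)$ and to $k-2j$ iterates. For large $k$, the number $\varepsilon$ there is $O(\lambda_m^j)$, with a constant independent of $j$, $k$ and $u$. This gives
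$$f^{k-j}(\omega_m)/r_m=\lambda_m^{-j}(u_mb_m+e_{j,k}),\qquad \lim_{j\to\infty}\limsup_{k\to\infty}\sup_u|e_{j,k}|=0.$$
For large $j$, the map $g_{m-1}^j$ omits $0$ and $\infty$ on $\lambda_m^{-j}\Delta_m$. These two points are fixed, so the earlier iterates omit them too. Hence $F_{m-1}^j\to g_{m-1}^j$ uniformly on $\lambda_m^{-j}\Delta_m$. Letting first $k$ and then $j$ tend to infinity, we obtain \eqref{transit}.

Thus the holomorphic maps
$$u\longmapsto\big((f^k(\omega_m)-y_m)/r_m\big)_{m=2}^{d-1}\in\C^{d-2}$$
converge uniformly to $u\mapsto(\Psi_m(u_mb_m)-p_{m-1})_m$, which has an isolated zero at $u^*$. By Rouch\'e's theorem in several variables, they have a zero in the polydisk for every large $k$. At this parameter $f^{k+1}(\omega_m)=\omega_m$ for all $m$.

For large $k$, the $d$ roots and the $d-2$ points $\omega_m$ are distinct. So they are all the critical points of $f$, and each is simple and periodic. Hence $f$ is postcritically finite and hyperbolic, with $L(f)\le k+1$. No $\omega_m$ is attracted to a root, so all roots are light. Finally,
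$$\sigma(f)\ge\frac{|r_d-r_1|}{|r_2-r_1|}=\prod_{m=2}^{d-1}|u_m|\lambda_m^{-k}=(d-1)^k\prod_{m=2}^{d-1}|u_m|,$$
and the last product is bounded away from $0$. Taking $k=L-1$ proves the theorem.
\end{proof}

\end{document}
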